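\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{times}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\DCF}{\mathrm{DCF}_0}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\nmdeg}{nmdeg}
\DeclareMathOperator{\re}{Re}

\title[Poizat's conjecture on generic differential equations]{Short Indiscernible Sequences and Poizat's Conjecture on Generic Differential Equations}
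\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Poizat's conjecture that a generic algebraic differential equation of order $h\geq 2$ and degree $d\geq 2$ is strongly minimal. We treat both meanings of ``generic'': the coefficients may be independent differential indeterminates, or algebraically independent constants. In both cases we also show that distinct nonconstant solutions, together with their first $h-1$ derivatives, are algebraically independent.

Known criteria for the independence of solutions reduce the problem to three solutions in the first case and two in the second. For nonconstant coefficients, an interpolation argument then removes the known restriction $d\geq 6$, and shows that adding a generic quadratic polynomial in $x$ to \emph{any} equation of order at least two makes it strongly minimal.

For constant coefficients, we show that every algebraic relation between solutions can be observed at an attracting equilibrium. We then rule out such relations using the poles of Poincar\'e's linearization, viewed as a function of the coefficients.
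\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a differentially closed field, a solution of a differential equation forks over an extension of the base field when the extension lowers its order. An equation is \emph{strongly minimal} if its solution set is infinite and each definable subset is finite or cofinite. This is a very strong form of irreducibility, and it is the starting point for many transcendence theorems, for instance for the Painlev\'e equations \cite{NP} and the $j$-function \cite{FS}. It is also hard to verify, since the definition ranges over all differential field extensions.

Baldwin, Freitag and Mutchnik \cite{BFM}, building on the degree of nonminimality of Freitag and Moosa \cite{FM}, measure forking by the number of terms of an indiscernible sequence needed to expose it. They make this number large by constructing highly transitive structures. They also show that in $\DCF$ it equals the degree of nonminimality, which is at most two \cite{FJM2}. Transitivity also appears here: we prove that generic equations are more transitive than a nonminimal type in $\DCF$ can be. The problem we settle is not considered in \cite{BFM}.

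\subsection{Generic equations}
For a polynomial $f(z_0,\dots,z_h)$ we write $f[x]=f(x,x',\dots,x^{(h)})$. The following conjecture goes back to Poizat \cite{Poi}; see \cite{DF} for its history.

\begin{conj}\label{poizat}
Let $h,d\geq 2$, and let $f(z_0,\dots,z_h)$ be a generic polynomial of total degree $d$. Then the equation $f[x]=0$ is strongly minimal.
\end{conj}

There are two ways to read this. Call $f$ \emph{differentially generic} if its coefficients are independent differential indeterminates over $\Q$, and \emph{constant generic} if they are constants that are algebraically independent over $\Q$. In both cases every monomial of degree at most $d$ occurs.

DeVilbiss and Freitag \cite{DF} proved the differentially generic case when $d$ is large compared with the degree of nonminimality. With the bound of Freitag, Jaoui and Moosa \cite{FJM2}, their theorem covers $d\geq 6$. For constant coefficients, the closest results are due to Jaoui. He showed that a generic polynomial \emph{vector field} is strongly minimal and geometrically trivial, first in the plane for degree at least three \cite{J1}, and then in every dimension and degree at least two \cite{J2}. The equation $f[x]=0$ does not belong to those families. It defines a rational vector field of a special shape on a hypersurface, with poles along the separant. As far as we know, the differentially generic case for $2\leq d\leq 5$ and the constant generic case have remained open. We prove both, in a stronger form.

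\begin{theorem}\label{main}
Let $h,d\geq 2$, and let $f(z_0,\dots,z_h)$ of degree $d$ be differentially generic or constant generic. Let $k$ be the algebraic closure of the differential field generated by its coefficients. Then:
\begin{enumerate}
\item The equation $f[x]=0$ is strongly minimal.
\item If $x_1,\dots,x_m$ are distinct nonconstant solutions, then the $mh$ elements $x_l^{(j)}$, for $1\leq l\leq m$ and $0\leq j<h$, are algebraically independent over $k$.
\end{enumerate}
\end{theorem}

Part (2) says more than geometric triviality, which would still allow algebraic relations between pairs of solutions.

\subsection{Nonconstant coefficients}
As in \cite{DF}, we reverse the roles of solutions and coefficients and count differential transcendence degrees. Our observation is that three solutions determine three of the coefficients by interpolation. This gives $3$-transitivity directly, with no need to linearize the equation. The argument is short, and it applies to any equation in which the coefficients of $1$, $x$ and $x^2$ are generic (Theorem \ref{threecoeff}).

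\subsection{Constant coefficients}
Most of our work goes into this case, where no such count is available. Studying a generic equation at a nonresonant equilibrium is an idea we take from Jaoui \cite{J1,J2}; see also Coutinho and Pereira \cite{CP}. We combine it with two further arguments.

The first is global. We choose $f$ close to a power of a stable linear equation. A nearest point argument then shows that the locus of any pair of solutions passes through a pair of equilibria.

The second is local. The Taylor coefficients of Poincar\'e's linearization have poles along infinitely many resonance divisors in the space of coefficients, whereas an algebraic relation can involve only finitely many poles. This reasoning is modelled on Eisenstein's theorem on the denominators of algebraic power series.

\subsection{Organization of the paper}
Section \ref{invariants} recalls the invariants and reduces Theorem \ref{main} to a statement about two or three solutions. Section \ref{nonconstant} treats nonconstant coefficients. Section \ref{constant} deduces the constant case from two propositions, which are proved in Sections \ref{attraction} and \ref{resonances}. Section \ref{consequences} gives a consequence for meromorphic functions and poses two questions.

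\section{Transitivity and the length of indiscernible sequences}\label{invariants}

We work in a saturated model of $\DCF$. Differential fields are small subfields of it, and $K\langle a\rangle$ is the differential field generated by $a$ over $K$.

\begin{definition}[\cite{FM}, {\cite[\S 2.1]{BFM}}]
Let $p\in S(A)$ be stationary, of finite Lascar rank greater than one. Then $\nmdeg(p)$ is the least number of realizations of $p$ over which $p$ has a nonalgebraic forking extension. The invariant $F_{ind}(p)$ is the least $n$ such that $\tp(a_n/Aa_0\dots a_{n-1})$ forks over $A$ for some nonconstant $A$-indiscernible sequence $(a_i)$ in $p$.
\end{definition}

The terms of a nonconstant indiscernible sequence are distinct. So if any $n$ distinct realizations of $p$ are independent, then $F_{ind}(p)\geq n$. Lower bounds are obtained from transitivity in this way in \cite[\S 5]{BFM}. In $\DCF$, however, $F_{ind}(p)=\nmdeg(p)\leq 2$ by \cite[\S 3.1]{BFM} and \cite{FJM2}. A stationary type of finite rank, any three distinct realizations of which are independent, therefore cannot have rank greater than one. We will use the following related result.

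\begin{definition}
Let $k$ be an algebraically closed differential field, and let $P\in k[z_0,\dots,z_h]$ be irreducible and involve $z_h$. The equation $P[x]=0$ has property $(C_m)$ if, for any distinct solutions $x_1,\dots,x_m\notin k$, the elements $x_l^{(j)}$, for $1\leq l\leq m$ and $0\leq j<h$, are algebraically independent over $k$.
\end{definition}

\begin{fact}[Freitag, Jaoui and Moosa \cite{FJM1}]\label{fjm}
Let $k$ and $P$ be as above, with $h\geq 2$.
\begin{enumerate}
\item Property $(C_3)$ implies $(C_m)$ for all $m$.
\item If $k$ consists of constants, then $(C_2)$ implies $(C_m)$ for all $m$.
\end{enumerate}
\end{fact}

\begin{lemma}\label{sm}
Suppose that $P[x]=0$ has $(C_m)$ for all $m$, and has only finitely many solutions in $k$. Then it is strongly minimal.
\end{lemma}

\begin{proof}
Any $m$ distinct solutions outside $k$ are independent realizations of the generic type of the equation, which is stationary. So these solutions form an infinite indiscernible set over $k$. By stability, no formula divides an indiscernible set into two infinite parts.
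\end{proof}

\section{Three generic coefficients are enough}\label{nonconstant}

\begin{theorem}\label{threecoeff}
Let $K$ be a differential field, and let $P\in K[z_0,\dots,z_h]$ involve $z_h$, where $h\geq 2$. Let $a=(a_0,a_1,a_2)$ be independent differential indeterminates over $K$, and let $k$ be the algebraic closure of $K\langle a\rangle$. Then
\begin{equation}\label{perturbed}
P[x]+a_2x^2+a_1x+a_0=0
\end{equation}
is strongly minimal. Any $m$ distinct solutions, together with their first $h-1$ derivatives, are algebraically independent over $k$.
\end{theorem}

\begin{proof}
Let $x_1,x_2,x_3$ be distinct solutions. The equations
\[
a_2x_l^2+a_1x_l+a_0=-P[x_l],\qquad l=1,2,3,
\]
form an invertible Vandermonde system for $a$. So $a=R(x_1,x_2,x_3)$, where $R$ is a triple of differential rational functions over $K$ that does not depend on the solutions. In particular, $K\langle x_1,x_2,x_3\rangle$ has differential transcendence degree three over $K$. Thus the $x_l$ are independent differential indeterminates over $K$.

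For any other triple of distinct solutions $\tilde x_l$, the map $x_l\mapsto\tilde x_l$ therefore extends to an isomorphism of differential fields over $K$, and this isomorphism fixes $a$. By quantifier elimination, all triples of distinct solutions have the same type over $K\langle a\rangle$.

Choose an irreducible factor $P_0$ of $P+a_2z_0^2+a_1z_0+a_0$ over $k$ that involves $z_h$. Let $b_1,b_2,b_3$ be independent generic solutions of $P_0[x]=0$ over $k$. They are distinct solutions of \eqref{perturbed}, they have the same type over $k$, and their derivatives of order less than $h$ are algebraically independent over $k$. These properties are preserved by automorphisms over $K\langle a\rangle$, so every triple of distinct solutions has them.

It follows that no solution lies in $k$, that \eqref{perturbed} has the same solutions as $P_0[x]=0$, and that this equation has $(C_3)$. Now apply Fact \ref{fjm}(1) and Lemma \ref{sm}.
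\end{proof}

The differentially generic case of Theorem \ref{main} follows. Take $a_0,a_1,a_2$ to be the coefficients of $1,z_0,z_0^2$ in $f$, and let $K$ be generated by the other coefficients.

\begin{example}
Two generic coefficients do not suffice, since $x''+a_1x+a_0=0$ is linear. The hypothesis $h\geq 2$ is needed for the independence statement. Indeed, for $P=z_1$ we obtain a Riccati equation, and its solutions with a given cross-ratio to three fixed solutions are rational in those three.
\end{example}

\section{Constant coefficients}\label{constant}

From now on $h,d\geq 2$, the polynomial $f$ is constant generic, and $k$ is the algebraic closure of the field generated by its coefficients. The pair $(k,f)$ is unique up to isomorphism. So we may assume that $k\subseteq\C$, and we may choose the coefficients of $f$ in any nonempty open set we like.

\begin{theorem}\label{c2}
The equation $f[x]=0$ has property $(C_2)$.
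\end{theorem}

The polynomial $f$ is irreducible over $k$. The constant solutions are the $d$ roots of $f(z_0,0,\dots,0)$, and these are exactly the solutions in $k$. So Theorem \ref{c2}, Fact \ref{fjm}(2) and Lemma \ref{sm} give the constant generic case of Theorem \ref{main}.

\subsection{Loci and equilibria}
Let $V\subseteq\C^{h+1}$ be the hypersurface $f=0$, and write $f_j=\partial f/\partial z_j$. Put
\[
\pi(z)=(z_0,\dots,z_{h-1}),\qquad s(z)=(z_1,\dots,z_h).
\]
Since $z_h^d$ occurs in $f$, the map $\pi\colon V\to\C^h$ is finite. On $V^\circ=V\setminus\{f_h=0\}$ it is a local isomorphism, and the equation defines there the vector field
\[
v=\sum_{j<h}z_{j+1}\frac{\partial}{\partial z_j}-\frac{\sum_{j<h}z_{j+1}f_j}{f_h}\,\frac{\partial}{\partial z_h}.
\]
We let $\pi$, $s$ and $v$ act on $V^n$ factor by factor.

The \emph{locus} of solutions $x_1,\dots,x_n$ is the irreducible variety $Z\subseteq V^n$ defined by all polynomials over $k$ that vanish at $u=(x_l^{(j)})_{l\leq n,\,j\leq h}$. Suppose that $Z$ meets $(V^\circ)^n$. Then $f_h[x_l]\neq0$ for each $l$, so $u'=v(u)$. Hence $v$ preserves the ideal of $Z$, and $Z\cap(V^\circ)^n$ is a union of trajectories of $v$.

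An \emph{equilibrium} is a root $p$ of $f(z_0,0,\dots,0)$, which we identify with the point $(p,0,\dots,0)\in V^\circ$. Expanding at $p$, we write
\[
\frac{f(p+z_0,z_1,\dots,z_h)}{f_h(p)}=\sum_{j=0}^h\chi_jz_j-Q(z),\qquad
\chi(T)=\sum_{j=0}^h\chi_jT^j=\prod_{i=1}^h(T-\lambda_i),
\]
where $Q$ has only terms of degree at least two. The $\lambda_i$ are the eigenvalues of $v$ at $p$. Call $p$ \emph{attracting} if they all have negative real part.

\begin{lemma}\label{basis}
\begin{enumerate}
\item The elements $p$, $f_h(p)$, $\lambda_1,\dots,\lambda_h$ and the coefficients of $Q$ form a transcendence basis of $k$ over $\Q$.
\item The $2h$ eigenvalues at two distinct equilibria are algebraically independent over $\Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) There are as many listed elements as coefficients of $f$, and the coefficients of $f$ are polynomials in them.

(2) Let $p\neq q$ be equilibria, and let $k_0$ be the algebraic closure of the field generated by the coefficients of $f(z_0,0,\dots,0)$. It contains $p$, $q$ and the nonzero elements $f_0(p)$, $f_0(q)$. For $1\leq j\leq h$, the polynomials $f_j(z_0,0,\dots,0)$ have degree $d-1\geq1$, and their coefficients are algebraically independent over $k_0$. So the $2h$ values $f_j(p),f_j(q)$, for $j\geq1$, are algebraically independent over $k_0$. These values are rational over $k_0$ in the $2h$ eigenvalues, because $f_h(p)=f_0(p)/\chi_0$ and $f_j(p)=\chi_jf_h(p)$, and likewise at $q$.
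\end{proof}

Fix an equilibrium $p$. Let $y=(y_1,\dots,y_h)$ and $\theta=\sum\lambda_iy_i\,\partial/\partial y_i$. We write $e_i$ for the standard basis vectors and $\alpha\cdot\lambda=\sum\alpha_i\lambda_i$. There is a unique series $\varphi=\sum_{|\alpha|\geq1}\varphi_\alpha y^\alpha$ over $k$ with linear part $y_1+\dots+y_h$ such that
\begin{equation}\label{formal}
\chi(\theta)\varphi=Q(\varphi,\theta\varphi,\dots,\theta^h\varphi).
\end{equation}
Indeed, for $|\alpha|\geq2$ this equation expresses $\chi(\alpha\cdot\lambda)\varphi_\alpha$ in terms of coefficients of lower degree, and $\chi(\alpha\cdot\lambda)\neq0$ by Lemma \ref{basis}. Put
\[
\Phi_p=(p+\varphi,\ \theta\varphi,\ \dots,\ \theta^{h-1}\varphi).
\]
Its Jacobian at $0$ is an invertible Vandermonde matrix. In particular, its components are algebraically independent over $\C$.

For $b\in\C^h$ we write $by=(b_1y_1,\dots,b_hy_h)$, and we put $e^{\lambda t}=(e^{\lambda_1t},\dots,e^{\lambda_ht})$.

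\begin{fact}[Poincar\'e; see {\cite[\S 5]{IY}}]
A holomorphic vector field whose eigenvalues at a zero are nonresonant and have negative real part is holomorphically conjugate to its linear part near that zero.
\end{fact}

Suppose that $p$ is attracting, and use $\pi$ as a chart at $p$. After rescaling the $y_i$, the first component of a linearizing map is $p$ plus a solution of \eqref{formal} with linear part $\sum y_i$. Its other components are obtained by applying $\theta$. So the linearizing map is $\Phi_p$. Thus $\Phi_p$ converges, and the trajectories of $v$ near $p$ are the curves $t\mapsto\Phi_p(be^{\lambda t})$, for $b$ small and $t\geq0$.

\subsection{Reduction to two propositions}
Theorem \ref{c2} will follow from one global and one local statement. In the second, $\mathbf 0=(0,\dots,0)$ and $\mathbf 1=(1,\dots,1)$.

\begin{prop}\label{global}
We can choose $f$ so that the locus of any one or two nonconstant solutions contains a point whose coordinates in $V$ are attracting equilibria.
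\end{prop}

\begin{prop}\label{local}
Let $p$ be an equilibrium, and let $c\in\C^h$. If the $2h$ components of $\Phi_p(y)$ and $\Phi_p(cy)$ are algebraically dependent over $k$, then $c=\mathbf 0$ or $c=\mathbf 1$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{c2}]
Choose $f$ as in Proposition \ref{global}. We will use the uniqueness of exponential expansions, in the following form. Suppose that $\sum_\gamma A_\gamma e^{\gamma t}=0$ for all $t\geq0$, where $\sum|A_\gamma|<\infty$, the $\gamma$ are distinct, and only finitely many $\gamma$ lie in each right half-plane. Then all $A_\gamma$ vanish. Otherwise, the nonzero terms for which $\re\gamma$ is greatest would give a nonzero trigonometric polynomial tending to zero.

\emph{One solution.} Let $x$ be a nonconstant solution with locus $Z$, so that $\dim Z\geq1$. Suppose that a nonzero polynomial $G$ over $k$ vanishes on $\pi(Z)$. The variety $Z$ contains an attracting equilibrium $p$, which is not an isolated point of $Z$. So $Z$ contains a point with coordinates $\Phi_p(b)$, for some small $b\neq\mathbf 0$. It then contains the trajectory of that point, and $G(\Phi_p(be^{\lambda t}))=0$ for $t\geq0$.

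The numbers $\alpha\cdot\lambda$ are distinct, so $G(\Phi_p(by))=0$ as a power series. Proposition \ref{local} gives $b=\mathbf 1$, which contradicts the independence of the components of $\Phi_p$. Hence $Z=V$.

\emph{Two solutions.} Let $x_1\neq x_2$ be nonconstant solutions with locus $Z$, and suppose that a nonzero polynomial $G$ over $k$ vanishes on $\pi(Z)\subseteq\C^{2h}$. The variety $Z$ contains a pair $(p,q)$ of attracting equilibria, with eigenvalues $\lambda$ and $\mu$. It is not contained in the diagonal, and by the first part both projections $Z\to V$ are dominant.

Consider the smooth points of $Z$ that lie off the diagonal and at which both projections are submersions. They form a nonempty Zariski open set, which is dense in $Z$ in the classical topology. So, arbitrarily near $(p,q)$, there is a point of $Z$ off the diagonal with coordinates $(\Phi_p(b),\Phi_q(\tilde b))$, where no entry of $b$ or $\tilde b$ is zero. Following its trajectory gives
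\[
G\bigl(\Phi_p(be^{\lambda t}),\Phi_q(\tilde be^{\mu t})\bigr)=0\qquad(t\geq0).
\]

If $p\neq q$, then the numbers $\alpha\cdot\lambda+\beta\cdot\mu$ are distinct by Lemma \ref{basis}(2). So $G(\Phi_p(y),\Phi_q(\tilde y))=0$ as a series in $2h$ independent variables. This forces $G=0$, a contradiction.

If $p=q$, we obtain $G(\Phi_p(by),\Phi_p(\tilde by))=0$. Rescaling $y$ gives $G(\Phi_p(y),\Phi_p(cy))=0$, where $c_i=\tilde b_i/b_i$. Here $c\neq\mathbf 0$, and $c\neq\mathbf 1$ because our point is off the diagonal. This contradicts Proposition \ref{local}.
\end{proof}

\section{Every locus passes through an equilibrium}\label{attraction}

In this section we prove Proposition \ref{global}. Let
\[
L(z)=\sum_{j=0}^h\binom hj z_j,\qquad\text{so that}\qquad L[x]=\Bigl(\frac{d}{dt}+1\Bigr)^hx.
\]
We will take $f$ close to $L^d-1$. We have
\[
s(z)=A\pi(z)+L(z)e_h,
\]
where $A$ is the companion matrix of $(T+1)^h$. Since $A+I$ is nilpotent, there is a Hermitian inner product on $\C^h$ for which $\|A+I\|\leq\frac12$ and $\|e_h\|=1$. Then $\re\langle A\xi,\xi\rangle\leq-\frac12\|\xi\|^2$ for all $\xi$. Let $B\subseteq\C^h$ be the closed ball of radius $12$ about $0$.

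\begin{lemma}\label{flow}
The following hold for every $f$ of degree $d$ sufficiently close to $L^d-1$.
\begin{enumerate}
\item For all $z\in V$, we have $\re\langle s(z),\pi(z)\rangle\leq-\frac14\|\pi(z)\|^2+2\|\pi(z)\|$.
\item The set $V\cap\pi^{-1}(B)$ lies in $V^\circ$. The trajectory of each of its points stays in this set for all $t\geq0$, and converges to an attracting equilibrium.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The functions $\pi$ and $L$ form a system of linear coordinates. So if $f$ is close enough to $L^d-1$, then on $V$ we have
\[
|L|^d\leq1+5^{-d}(1+\|\pi\|+|L|)^d.
\]
Hence $|L|\leq1+\frac15(1+\|\pi\|+|L|)$, and so $|L|\leq2+\frac14\|\pi\|$. The inequality now follows from $s=A\pi+Le_h$.

(2) The hypersurface $L^d=1$ consists of the $d$ disjoint graphs $L=\omega$, where $\omega^d=1$. Since $B$ is compact, the implicit function theorem applies to all nearby $f$. Over $B$, the hypersurface $V$ is then the union of $d$ disjoint holomorphic graphs $L=\ell_\omega(\pi)$, on which $f_h\neq0$ and $\|d\ell_\omega\|\leq\frac14$.

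On such a graph, the vector field is $v_\omega(\xi)=A\xi+\ell_\omega(\xi)e_h$ in the chart $\pi$. By (1), it points into $B$ along the boundary. Moreover,
\[
\re\langle v_\omega(\xi)-v_\omega(\eta),\,\xi-\eta\rangle\leq-\tfrac14\|\xi-\eta\|^2\qquad(\xi,\eta\in B).
\]
So the flow maps $B$ into itself by contractions, and all trajectories converge to a zero of $v_\omega$. At this zero $s=0$, so it is an equilibrium. By the same inequality, its eigenvalues have real part at most $-\frac14$.
\end{proof}

Outside $B$, a trajectory may run into the separant, so we cannot simply follow the flow until it enters $B$. We use nearest points instead.

\begin{lemma}\label{nearest}
Let $W\subseteq\C^N$ be a closed irreducible variety of dimension $e\geq1$, and fix a Hermitian inner product on $\C^N$. For a dense set of $a\in\C^N$, every point of $W$ nearest to $a$ is a smooth point of $W$. At such a point $\xi$, the vector $\xi-a$ is orthogonal to the tangent space.
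\end{lemma}

\begin{proof}
Let $\xi\in W$ be nearest to $a$, and let $\xi+\eta t^r+O(t^{r+1})$ be a holomorphic arc in $W$. Letting $t\to0$ in every direction, we see that $\langle\eta,\xi-a\rangle=0$. The leading coefficients $\eta$ of such arcs make up the tangent cone of $W$ at $\xi$, which has dimension $e$; see \cite[\S 8]{Ch}. This proves the last assertion. It also shows that $a$ lies in a complex affine subspace of dimension at most $N-e$, depending only on $\xi$.

The set of pairs $(\xi,a)$ with $\xi$ singular and nearest to $a$ is semialgebraic. Its real dimension is therefore at most $2(e-1)+2(N-e)<2N$. So its projection to the $a$-coordinate has dense complement.
\end{proof}

\begin{proof}[Proof of Proposition \ref{global}]
Choose a constant generic $f$ satisfying Lemma \ref{flow}. Let $Z\subseteq V^n$, with $n\leq2$, be the locus of nonconstant solutions $x_1,\dots,x_n$. Since $\pi$ is finite, $W=\pi(Z)$ is closed, irreducible and of positive dimension.

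Let $G$ be a polynomial over $k$ that vanishes on $W$. Differentiating the relation that $G$ imposes on the $x_l^{(j)}$, we see that $dG_{\pi(z)}(s(z))=0$ for all $z\in Z$. So $s(z)$ is tangent to $W$ whenever $\pi(z)$ is a smooth point of $W$.

Give $\C^{nh}$ the direct sum inner product. By Lemma \ref{nearest}, there are points $a_r\to0$ and $z^r\in Z$ such that $\pi(z^r)$ is a smooth point of $W$ nearest to $a_r$. Then
\[
\langle s(z^r),\,\pi(z^r)-a_r\rangle=0.
\]
The points $\pi(z^r)$ are bounded, and $\pi$ is proper on $V^n$. So a subsequence of the $z^r$ converges to some $z\in Z$ with $\langle s(z),\pi(z)\rangle=0$. Summing Lemma \ref{flow}(1) over the factors gives
\[
0\leq-\tfrac14\|\pi(z)\|^2+2\sqrt2\,\|\pi(z)\|.
\]
Hence $\|\pi(z)\|\leq8\sqrt2<12$, and each coordinate of $z$ lies over $B$.

By Lemma \ref{flow}(2), the point $z$ lies in $(V^\circ)^n$, and its trajectory converges to a tuple of attracting equilibria. This trajectory is contained in the closed set $Z$, so its limit lies in $Z$.
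\end{proof}

\section{Resonances}\label{resonances}

In this section we prove Proposition \ref{local}. Fix an equilibrium $p$, and write $\Phi=\Phi_p$. Let $K\subseteq k$ be the purely transcendental field generated by the basis in Lemma \ref{basis}(1).

Fix indices $i\neq j$, and for $m\geq2$ put
\[
\Delta_m=\lambda_j-m\lambda_i.
\]
An \emph{$m$-valuation} is a valuation on $k$ that extends the $\Delta_m$-adic valuation of $K$. We write $\OO$ for its valuation ring and $\mathfrak m$ for its maximal ideal.

A given nonzero element of $k$ is a unit for every $m$-valuation once $m$ is large enough. Indeed, this holds for the nonzero coefficients of its minimal polynomial over $K$, and then both the element and its inverse are integral.

We first show that $\Phi$ really has a pole at each of these valuations, and that a single change of variables removes it.

\begin{lemma}\label{pole}
Fix an $m$-valuation, and let $\rho=\varphi_{me_i}$.
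\begin{enumerate}
\item If $|\alpha|\geq2$ and $\alpha\neq me_i$, then $\chi(\alpha\cdot\lambda)$ is a unit.
\item The element $\Delta_m\rho$ is a unit. In particular, $\rho\notin\OO$.
\item There is $\Psi\in\OO[[w_1,\dots,w_h]]^h$ such that $\Phi(y)=\Psi(y+\rho y_i^me_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A factor $\alpha\cdot\lambda-\lambda_l$ of $\chi(\alpha\cdot\lambda)$ is a unit unless $\alpha-e_l=r(me_i-e_j)$ for some $r\in\Q$. In that case, summing the coordinates gives $r>0$. The $j$th coordinate then forces $l=j$, $\alpha_j=0$ and $r=1$. So $\alpha=me_i$.

(2) We have $\chi(m\lambda_i)=-\Delta_m\prod_{l\neq j}(m\lambda_i-\lambda_l)$, and the product is a unit. By \eqref{formal}, it is therefore enough to show that the coefficient $R$ of $y_i^m$ in $Q(\varphi,\dots,\theta^h\varphi)$ is a unit.

Set $y_l=0$ for $l\neq i$ in \eqref{formal}. We see that $R$ is a polynomial over $\Q$ in the $\lambda_l$, the coefficients of $Q$, and the inverses of $\chi(a\lambda_i)$ for $2\leq a<m$. So it suffices to find one point of the divisor $\Delta_m=0$ at which these inverses are defined and $R\neq0$.

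Take $Q=z_0^2$, $\lambda_i=1$, $\lambda_j=m$, and $\lambda_l=0$ for the other $l$. Then
\[
\chi(a)=(a-1)(a-m)a^{h-2}<0\qquad(2\leq a<m).
\]
The values $\kappa_a$ of $\varphi_{ae_i}$ at this point satisfy $\kappa_1=1$ and $\chi(a)\kappa_a=\sum_{0<b<a}\kappa_b\kappa_{a-b}$. By induction, $(-1)^{a-1}\kappa_a>0$ for $a<m$. So all terms of $R=\sum_{0<b<m}\kappa_b\kappa_{m-b}$ have sign $(-1)^m$, and $R\neq0$.

(3) This is the Poincar\'e--Dulac normal form at the resonance. Put $w=y+\rho y_i^me_j$, and write $\varphi(y)=\psi(w)$. The linear part of $\psi$ is $\sum w_l$, and the coefficient of $w_i^m$ in $\psi$ is zero by the choice of $\rho$. In the new coordinates,
\[
\theta=\sum_l\lambda_lw_l\frac{\partial}{\partial w_l}-\Delta_m\rho\,w_i^m\frac{\partial}{\partial w_j}.
\]
By (2), this operator has coefficients in $\OO$, and its last term raises degrees by $m-1\geq1$. So for $|\alpha|\geq2$, equation \eqref{formal} expresses $\chi(\alpha\cdot\lambda)\psi_\alpha$ as a polynomial over $\OO$ in coefficients of $\psi$ of lower degree. By (1) and induction, $\psi\in\OO[[w]]$. Take $\Psi=(p+\psi,\theta\psi,\dots,\theta^{h-1}\psi)$.
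\end{proof}

An algebraic relation will give a congruence at almost every $m$-valuation. The next lemma solves these congruences.

\begin{lemma}\label{congruence}
Let $a,b\in k$. Suppose that, for all large $m$, we have $a^m-b\in\mathfrak m$ for every $m$-valuation. Then $a=b=0$ or $a=b=1$.
\end{lemma}

\begin{proof}
Nonzero elements are eventually units, so if one of $a,b$ is zero then so is the other. Assume that both are nonzero.

Let $K_0\subseteq\C$ be generated by the transcendence basis with $\lambda_j$ omitted, and let $\tau=\lambda_j/\lambda_i$. Then $K=K_0(\tau)$. Regard $\tau$ as a variable, and embed $K(a,b)$ over $K$ in the algebraically closed field of convergent Puiseux series at $\tau=\infty$. For large $m$, the resulting functions are meromorphic at $\tau=m$, and the order of vanishing there extends to an $m$-valuation. Hence
\[
a(m)^m=b(m)\qquad\text{for all large }m.
\]

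Write $a=\gamma\tau^re^{g}$ and $b=\gamma_1\tau^{r_1}e^{g_1}$, where $g$ and $g_1$ are Puiseux series in negative powers of $\tau$. Since $m\log|a(m)|=O(\log m)$, we have $r=0$. Put
\[
H=\tau g-r_1\log\tau-g_1.
\]
Then $\gamma^me^{H(m)}=\gamma_1$ for large $m$. Since $dH/d\tau\to0$, we have $H(m+1)-H(m)\to0$. Comparing consecutive values of $m$ shows first that $\gamma=1$, and then that $H(m)$ is eventually constant. As $H$ is a Puiseux series plus a multiple of $\log\tau$, it must be constant: otherwise its leading nonconstant term would prevent this.

Differentiating $H$ now gives
\[
g=\frac1b\frac{db}{d\tau}-\frac{\tau}{a}\frac{da}{d\tau}.
\]
So both $g$ and $e^g=a$ are algebraic functions. The exponential of a nonconstant algebraic function is transcendental, so $g$ is constant, and hence zero. Thus $a=1$. Then $b(m)=1$ for all large $m$, so $b=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
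Suppose that $G(\Phi(y),\Phi(cy))=0$, where $G(X,\tilde X)$ is a nonzero polynomial over $k$ and $c\notin\{\mathbf 0,\mathbf 1\}$. This identity is a system of polynomial equations for $c$ over the algebraically closed field $k$. So we may assume that $c\in k^h$. For this $c$, choose $G$ of least possible degree.

The components of $\Phi(y)$ are algebraically independent, so $G$ involves some variable $\tilde X_l$. By minimality, $\partial G/\partial\tilde X_l$ does not vanish at $(\Phi(y),\Phi(cy))$. Put $\Gamma(y,\tilde y)=G(\Phi(y),\Phi(\tilde y))$. Since the Jacobian of $\Phi$ is invertible at $0$, there is an index $j$ such that
\[
E(y)=\frac{\partial\Gamma}{\partial\tilde y_j}(y,cy)\neq0.
\]
Fix a monomial $y^\beta$ whose coefficient $E_\beta$ in $E$ is nonzero.

Let $i\neq j$. Take $m>|\beta|+1$ so large that, for every $m$-valuation, the coefficients of $G$ and the entries of $c$ lie in $\OO$, and $E_\beta$ is a unit. Fix an $m$-valuation, and let $\rho$ and $\Psi$ be as in Lemma \ref{pole}. Put
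\[
\Gamma_0(w,\tilde w)=G(\Psi(w),\Psi(\tilde w))\in\OO[[w,\tilde w]].
\]
The series $\Gamma_0$ and $\Gamma$ have the same terms of degree less than $m$. So the coefficient of $w^\beta$ in $(\partial\Gamma_0/\partial\tilde w_j)(w,cw)$ is $E_\beta$.

Substitute $w=y+\rho y_i^me_j$ and $\tilde w=cy+\rho c_i^my_i^me_j$. The identity $\Gamma(y,cy)=0$ becomes
\[
\Gamma_0(w,\ cw+\sigma w_i^me_j)=0,\qquad\text{where }\sigma=\rho\,(c_i^m-c_j).
\]
By Taylor's formula, modulo terms of degree at least $2m$,
\[
\Gamma_0(w,cw)+\sigma\,w_i^m\,\frac{\partial\Gamma_0}{\partial\tilde w_j}(w,cw)\equiv0.
\]
The monomial $w^\beta w_i^m$ has degree less than $2m$, and its coefficient in $\Gamma_0(w,cw)$ lies in $\OO$. So $\sigma E_\beta\in\OO$, and hence $\sigma\in\OO$. Since $\rho\notin\OO$, we conclude that $c_i^m-c_j\in\mathfrak m$.

This holds for all large $m$ and every $m$-valuation. By Lemma \ref{congruence}, $c_i=c_j\in\{0,1\}$. Since $h\geq2$ and $i\neq j$ was arbitrary, $c$ is $\mathbf 0$ or $\mathbf 1$, a contradiction.
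\end{proof}

This completes the proof of Theorem \ref{c2}, and with it that of Theorem \ref{main}.

\section{Meromorphic solutions and further questions}\label{consequences}

\begin{cor}
Let $h,d\geq2$, and let $f\in\C[z_0,\dots,z_h]$ be constant generic of degree $d$. Let $x_1(t),\dots,x_m(t)$ be distinct nonconstant meromorphic solutions of $f[x]=0$ on a domain in $\C$. Then these functions and their first $h-1$ derivatives are algebraically independent over $\C(t)$.
\end{cor}

\begin{proof}
By Theorem \ref{main}, the $x_l$ are independent realizations of a minimal type over $k$ whose geometry is trivial. Such a type is orthogonal to every type internal to the constants, and the type over $k$ of any tuple from $\C(t)$ is internal to the constants. So $(x_1,\dots,x_m)$ is independent from $\C(t)$ over $k$.
\end{proof}

\begin{remark}
Every translate $x(t+c)$ of a solution is again a solution. So the corollary shows that distinct translates of a nonconstant solution are algebraically independent on any common domain.
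\end{remark}

Our two arguments use genericity in different ways, and neither covers the following cases.

\begin{question}
Does Theorem \ref{main} hold when the coefficients of $f$ are polynomials in $t$ of a fixed positive degree, with algebraically independent constant coefficients?
\end{question}

\begin{question}
For given $h,d\geq2$, do the polynomials $f$ over $\Q$ for which $f[x]=0$ is strongly minimal form a Zariski dense set?
\end{question}

\begin{thebibliography}{99}

\bibitem{BFM} J.~T. Baldwin, J. Freitag and S. Mutchnik, \emph{Simple homogeneous structures and indiscernible sequence invariants}, arXiv:2405.08211.

\bibitem{Ch} E.~M. Chirka, \emph{Complex analytic sets}, Kluwer, 1989.

\bibitem{CP} S.~C. Coutinho and J.~V. Pereira, \emph{On the density of algebraic foliations without algebraic invariant sets}, J. Reine Angew. Math. 594 (2006), 117--135.

\bibitem{DF} M. DeVilbiss and J. Freitag, \emph{Generic differential equations are strongly minimal}, Compos. Math. 159 (2023), 1387--1412.

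\bibitem{FJM1} J. Freitag, R. Jaoui and R. Moosa, \emph{When any three solutions are independent}, Invent. Math. 230 (2022), 1249--1265.

\bibitem{FJM2} J. Freitag, R. Jaoui and R. Moosa, \emph{The degree of nonminimality is at most 2}, J. Math. Log. 23 (2023).

\bibitem{FM} J. Freitag and R. Moosa, \emph{Bounding nonminimality and a conjecture of Borovik--Cherlin}, J. Eur. Math. Soc. 27 (2025).

\bibitem{FS} J. Freitag and T. Scanlon, \emph{Strong minimality and the $j$-function}, J. Eur. Math. Soc. 20 (2018), 119--136.

\bibitem{IY} Yu. Ilyashenko and S. Yakovenko, \emph{Lectures on analytic differential equations}, Grad. Stud. Math. 86, Amer. Math. Soc., 2008.

\bibitem{J1} R. Jaoui, \emph{Generic planar algebraic vector fields are strongly minimal and disintegrated}, Algebra Number Theory 15 (2021), 2449--2483.

\bibitem{J2} R. Jaoui, \emph{On the density of strongly minimal algebraic vector fields}, preprint, 2023.

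\bibitem{NP} J. Nagloo and A. Pillay, \emph{On algebraic relations between solutions of a generic Painlev\'e equation}, J. Reine Angew. Math. 726 (2017), 1--27.

\bibitem{Poi} B. Poizat, \emph{C'est beau et chaud}, Groupe d'\'etude de th\'eories stables 3 (1980--1982).

\end{thebibliography}

\end{document}
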